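\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\centerline{\Large Existence of Dirac Structures on Closed Manifolds}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that, on a closed manifold of any dimension, every almost Dirac structure of even rank is homotopic to a Dirac structure. Even rank is the parity of Poisson structures. For this parity there is thus no topological obstruction to Courant integrability, in contrast with Bott's obstruction for foliations. The structures we build consist of presymplectic foliations of various dimensions, joined along walls where transverse Poisson structures die out.
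\end{abstract}

\section{Introduction}

A Dirac structure on a manifold $M$ is a maximal isotropic subbundle $L$ of $TM\oplus T^*M$ whose sections are closed under the Courant bracket \cite{Co}. Weinstein and Zambon \cite{WZ} take Dirac manifolds as the phase spaces to be prequantized, because they accommodate constraints and symmetries together. Their main example, built on an observation of LeBrun, is presymplectic at one end and Poisson at the other. We ask how much global twisting such a phase space can have.

Without the bracket condition, $L$ is called an almost Dirac structure. A metric identifies these with sections of the bundle $O(TM)$ of orthogonal groups, in such a way that $T^*M$ is the identity \cite{Co}. All Poisson structures lie in one homotopy class of sections, and so do all presymplectic structures. The other classes measure what is topologically new in Dirac geometry, and the basic existence problem is to decide which of them contain an integrable structure.

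\subsection{Foliations}
A plane field $F$ defines the almost Dirac structure $F\oplus F^\circ$, which is integrable exactly when $F$ is. Bott \cite{Bo} found characteristic classes which prevent a plane field from being homotopic to a foliation. The existence problem for foliations was reduced to homotopy theory by Haefliger \cite{Ha} on open manifolds and by Thurston \cite{Th1,Th2} on closed ones.

\subsection{Presymplectic and Poisson structures}
Here an existence problem arises once the degeneracy is prescribed. On open manifolds there are $h$-principles for symplectic forms \cite{Gr} and for regular Poisson structures \cite{FF}. On closed manifolds there are $h$-principles for closed 2-forms of corank one \cite{McD} and for folded symplectic forms \cite{CdS}. All of these stay inside the two homotopy classes just mentioned.

\subsection{Dirac structures}
Scott \cite{Sc} described Dirac structures in dimensions two and three, and on surfaces every almost Dirac structure is integrable. We know of no general existence theorem in higher dimensions.

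The \emph{rank} of $L$ at a point is the dimension of its projection to $TM$. Its parity is locally constant. The structures of even rank correspond to the sections of $SO(TM)$. They include all Poisson structures and, when $\dim M$ is even, all presymplectic ones.

\begin{theorem}\label{main}
On a closed manifold, every almost Dirac structure of even rank is homotopic to a smooth Dirac structure.
\end{theorem}

The bracket here is the standard one, without a twisting 3-form. For instance, if $F$ is any plane field of even dimension, then $F\oplus F^\circ$ can be deformed to a Dirac structure, even when Bott's classes show that $F$ cannot be deformed to a foliation. We do not treat odd rank; see Section \ref{remarks}.

The proof stratifies $M$ by the dimension $j$ of $L\cap TM$, following Miller's filtration of the orthogonal group \cite{Mi}. Around a stratum with $j\ge4$ we put a presymplectic foliation of dimension $j$. We pass from one foliation to the next by scaling a transverse Poisson structure to zero with a Casimir function, a device also used in \cite{CM}. We first build such a structure on an auxiliary manifold and then pull it back, as in Haefliger's method and its developments \cite{LM,FPT}. The pullback is singular along the wrinkles of Eliashberg and Mishachev \cite{EM1}. The main step is to remove these wrinkles, by an induction which alternates between leaves of dimension one and leaves of dimension at least three. The stratum $j=2$ needs a separate argument.

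\subsection{Organization of the paper}
Section \ref{secdir} sets up the tools. Section \ref{seclay} constructs the auxiliary Dirac manifold. Sections \ref{secwr} and \ref{secfam} remove wrinkles, and Section \ref{secreg} applies this to obtain a Dirac structure around the strata with $j\geq 4$. Section \ref{sectwo} extends it over $M$. Some open questions follow in Section \ref{remarks}.

\section{Dirac manifolds and formal maps}\label{secdir}

\subsection{Operations on Dirac structures}
We refer to \cite{Co,Gu} for the facts recalled here. Let $C(L)$ be the projection of $L$ to $TM$, call its codimension the \emph{corank}, and put $\ker L=L\cap TM$. At a point, $L$ is determined by $C(L)$ together with a 2-form on it, whose kernel is $\ker L$. It is also determined by $\ker L$ together with a bivector on $TM/\ker L$. So $\dim\ker L$ has the parity of the rank. The condition $\dim\ker L=j$ defines a submanifold $\mathcal S_j$ of the bundle of maximal isotropic subspaces, with normal space $\wedge^2(\ker L)^*$.

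A 2-form $b$ acts by the gauge transformation $e^bL=\{X\oplus(\xi+i_Xb):X\oplus\xi\in L\}$. This preserves integrability if $b$ is closed, but we use other $b$ as well. Scaling, $cL=\{cX\oplus\xi\}$ for $c>0$, also preserves integrability. If $V=\ker L$ has constant dimension, $cL$ extends smoothly to $c=0$, with value $V\oplus V^\circ$.

A function $s$ is a \emph{Casimir} if $ds\in L$. A Dirac structure on $N\times\RR^m$ for which the coordinates of $\RR^m$ are Casimirs is the same thing as a smooth family of Dirac structures on $N$.

A linear map $F:E\to T_yN$ is \emph{transverse} to $L$ if $F(E)+C(L)=T_yN$. Then $F^*L=\{v\oplus F^*\xi:Fv\oplus\xi\in L\}$ is maximal isotropic, has the corank of $L$, and depends smoothly on the data. Smooth transverse maps pull Dirac structures back to Dirac structures.

\begin{definition}
A \textbf{formal map} $(f,F)$ from $Y$ to a Dirac manifold $(N,L)$ is a map $f$ covered by a bundle map $F:TY\to TN$ transverse to $L$. It is \textbf{holonomic} on an open set if $F-df$ takes values in $\ker L$ there. A formal map $(\tilde f,\tilde F)$ to $(\tilde N,\tilde L)$ is a \textbf{lift} of $(f,F)$ if there is a transverse map $e$ to $N$, defined near $\tilde f(Y)$, with $\tilde L=e^*L$, $f=e\tilde f$ and $F=de\circ\tilde F$.
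\end{definition}

Where $(f,F)$ is holonomic, $F^*L=f^*L$ is integrable. A lift satisfies $\tilde F^*\tilde L=F^*L$, and is holonomic wherever $(f,F)$ is.

\begin{lemma}\label{glue}
Let $(f,F)$ and $(\tilde f,\tilde F)$ be formal maps on open sets $U$ and $\tilde U$ covering $Y$, the second a lift of the first over $U\cap\tilde U$. After shrinking the cover, there is a formal map on $Y$ which is a lift of each. The same holds with parameters, and for the underlying maps alone.
\end{lemma}
\begin{proof}
Using an exponential map, extend $\tilde f$ to a map $\tilde e$ defined near $\tilde U\times0$ in $\tilde U\times\RR^m$ and submersive along $\RR^m$. Over $U\cap \tilde U$ write $e\tilde e=\exp_fA$. Take a surjection $A':U\times\RR^{m'}\to f^*TN$. Choose functions $\chi_1,\chi_2$ supported in $\tilde U,U$, such that $\Int\{\chi_1=1\}$ and $\{\chi_2>0\}$ cover $Y$. Near the zero section, $e'=\exp_f(\chi_1A+\chi_2A')$ is transverse to $L$, and it equals $e\tilde e$ where $\chi_2=0$. Hence $e'^*L$ over $U$ and $\tilde e^*\tilde L$ over $\Int\{\chi_2=0\}$ define a Dirac structure near $Y\times0$ in $Y\times\RR^{m+m'}$. Map $Y$ to the zero section. Lift $\tilde F$ through $d\tilde e$ where $\chi_1=1$, lift $F$ through $de'$ where $\chi_2>0$, and take a convex combination.
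\end{proof}

\begin{lemma}\label{moser}
Let $L_0$ and $L_1=e^BL_0$, with $B$ closed, be Dirac structures which agree at $x$ and have kernels of constant dimension. Then they are isomorphic near $x$, by a diffeomorphism preserving the Casimirs.
\end{lemma}
\begin{proof}
All $e^{\tau B}L_0$ agree at $x$. So on a small submanifold through $x$ complementary to the kernel they induce Poisson structures $\pi_\tau$. Write $B=d\eta$ with $\eta(x)=0$. By Moser's argument, the flow of $\pm\pi_\tau(\eta,\cdot)$ carries $\pi_0$ to $\pi_1$, and it preserves Casimirs. Finally, $L_i$ is the pullback of $\pi_i$ by the projection along the foliation $\ker L_i$, on whose leaves the Casimirs are constant.
\end{proof}

If $L$ meets $\mathcal S_j$ transversely along $P$, with kernel $V$ there, its \emph{normal derivative} is the resulting isomorphism from the normal bundle of $P$ to $\wedge^2V^*$.

\begin{lemma}\label{patch}
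Suppose that $L'$, defined near the compact submanifold $P$, has the same kernel and normal derivative along $P$ as $L$. Then $L$ can be made equal to $L'$ near $P$ by a homotopy supported near $P$ which creates no new points with $\dim\ker\ge j$. The homotopy is stationary near any closed set near which $L=L'$.
\end{lemma}
\begin{proof}
A bivector field $\pi$ acts by $X\oplus\xi\mapsto(X+\pi\xi)\oplus\xi$, preserving kernels and normal derivatives. Use this action to make $L=L'$ on $P$. Then interpolate linearly with a cutoff function, in tubular coordinates for $\mathcal S_j$. The normal coordinate is the common normal derivative plus $O(\mathrm{dist}(\cdot,P)^2)$, so it has no new zeros.
\end{proof}

\subsection{Two $h$-principles}
A \emph{Haefliger structure} on a vector bundle $\nu\to P$ of rank $q$ is a germ, along the zero section, of a foliation of codimension $q$ transverse to the fibers. Haefliger's theorem \cite{Ha} says that if $\dim P\le q+1$ such structures exist and extend from $\partial P$. We also use Gromov's theorem \cite{Gr,EM}: an open relation invariant under diffeomorphisms satisfies the relative $h$-principle near any polyhedron of positive codimension. In particular, this applies to maps transverse to a foliation.

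Let $\cR$ be such a relation on $q$-manifolds. An \emph{$\cR$-structure} is a Haefliger structure with compatible solutions of $\cR$ on its local leaf spaces. Taking jets along the fibers gives a formal solution of $\cR$ on $\nu$. The next lemma is Haefliger's argument.

\begin{lemma}\label{HG}
If $P$ is compact and $\dim P<q$, every formal solution on $\nu$ is homotopic to one given by an $\cR$-structure.
\end{lemma}
\begin{proof}
We extend over the cells $D^i\subset\RR^q$ one at a time, identifying $\nu$ with $T\RR^q$. Near $\partial D^i$ in $\RR^q$, Gromov's theorem deforms the zero section to a map transverse to the given foliation, with differential homotopic to this identification. That map pulls back an actual solution of $\cR$. Since $i<q$, Gromov's theorem extends this solution near $D^i$ in the given formal class. It defines an $\cR$-structure on the cell. On a collar of $\partial D^i$ we use the pullback of the old structure by the deformation.
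\end{proof}

The following lemma adapts an argument of McDuff \cite{McD}.

\begin{lemma}\label{ample}
Let $L$ be a Dirac structure. Put $d=2$ if its rank is even and $d=1$ if it is odd. A 2-form $b$ with $\dim\ker e^bL\le d$ is homotopic through such forms to an exact one, relative to any closed set near which a primitive of $b$ is given.
\end{lemma}
\begin{proof}
The condition on $d\eta$ is an open relation on 1-jets of $\eta$. By convex integration \cite{Gr,EM} it suffices to see that it is ample. In a principal subspace, $d\eta$ varies by $\theta\wedge\xi$ with $\theta$ fixed. If $\theta$ vanishes on $C(L)$, nothing changes. Otherwise the 2-form on $C(L)\cap\ker\theta$ is fixed; let $m$ be the dimension of its kernel. The kernel on $C(L)$ has dimension $m+1$ for $\xi$ in an affine subspace of codimension $m$, and dimension $m-1$ for all other $\xi$. So the relation is empty, or everything, or the complement of an affine subspace of codimension $d+1\ge2$.
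\end{proof}

\section{Layered Dirac manifolds}\label{seclay}

A \textbf{standard family} of length $r$ is a family of constant Poisson structures
\begin{equation}\label{std}
\pi_s=\delta_1(s)\Big(\pi_1+\delta_2(s)\big(\pi_2+\dots+\delta_r(s)\pi_r\big)\Big)
\quad\text{on}\quad\RR^q=\RR^a\times W_1\times\dots\times W_r .
\end{equation}
Here $s$ lies near $0$ in a Euclidean space, the $\delta_i$ are smooth and vanish at $0$, and the $(W_i,\pi_i)$ are nonzero symplectic vector spaces. For $r=0$ it is the zero structure on $\RR^a$.

\begin{definition}
Let $(N,L)$ be a Dirac manifold with a finite ordered list of functions $s_j$, each defined near the set $\{s_i\ge0\text{ for all }i<j\}$. The points of this set where $s_j=0$ form the $j$-th \textbf{wall}. Let $I(y)$ be the set of indices of the walls containing $y$. We call $N$ \textbf{layered} at $y$ if near $y$
$$L=e^B(s_I,p)^*\pi,\qquad I=I(y),$$
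where $B$ is closed, $(s_I,p)$ is a submersion to $\RR^I\times\RR^q$, and $\pi$ is a standard family with parameters in $\RR^I$. Such a presentation is a \textbf{chart}.
\end{definition}

This property passes to transverse pullbacks. Away from its wall only the sign of $s_j$ matters, so these functions are easily patched when we apply Lemma \ref{glue}.

Until the end of Section \ref{secreg}, $M$ is closed of dimension $n\ge6$, and $L$ is an almost Dirac structure of even rank on $M$. Let $K$ be the largest even integer with $K(K-1)/2\le n$. After a perturbation, $\dim\ker L\le K$.

\begin{proposition}\label{model}
After a homotopy of $L$ there are a compact set $D\subset M$, an open set $O\supset D$, a Dirac manifold $(N,L_N)$ with functions $s_2,s_4,\dots,s_{K-2}$, and a formal map $(f,F):O\to N$, such that:
\begin{enumerate}
\item[(a)] $L=e^bF^*L_N$ on $O$, for some 2-form $b$;
\item[(b)] $\dim\ker L\le2$ outside $\Int D$;
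\item[(c)] $Y=\{s_2f\ge0\}$ is compact, and $s_2f>0$ on $D$;
\item[(d)] $N$ is layered wherever $s_2\geq0$, with charts satisfying $|I|+q\le n-4$ and $|I|+a\ge n-K$.
\end{enumerate}
\end{proposition}

\begin{proof}
We prove the following by descending induction on the even integer $j\geq2$.

\smallskip
$(H_j)$ \emph{There are $D$, $O$ and a formal map satisfying \emph{(a)}, with $\dim\ker L\le j$ outside $\Int D$. The target is $N_j\times\RR^{j/2}$, where $N_j$ is layered by $s_{j+2},\dots,s_{K-2}$ and the second factor has the zero Poisson structure. The charts of the product satisfy $|I|+q\le n-j-2$ and $|I|+a\ge n-K$.}
\smallskip

For $j=K$ take $D=O=\emptyset$. The $\RR^{j/2}$-component of $f$ can be changed freely, so $(H_2)$ gives the proposition, with $s_2$ the coordinate on the factor $\RR$. We now assume $(H_j)$ with $j\ge4$, and prove $(H_{j-2})$.

Enlarge $D$ to a smooth domain in $O$. After a small gauge transformation, $L$ and $L|_{\partial D}$ are transverse to $\mathcal S_j$ outside $\Int D$. The intersection is a compact submanifold $P$ with boundary $A\subset\partial D$. Let $V$ be the kernel along $P$. Put $c=j/2-1$ and $m=n-j-c-1$. Since $j\ge4$,
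\begin{equation}\label{dim}
\dim P=n-j(j-1)/2\le m .
\end{equation}
Write $F=(F_0,\xi_0,\dots,\xi_c)$. The $\xi_i$ are independent covectors in $L$, so they annihilate $V$. By \eqref{dim} and obstruction theory, $\xi_1,\dots,\xi_c$ extend over $P$ as independent sections of $V^\circ$. Let $t$ be the first coordinate of $\RR^{j/2}$, and arrange $t\circ f=2$. We extend $(f,F,b)$ along $P$ in three stages, so that $e^bF^*L_N$ always has kernel $V$. The first two stages occupy successive collars of $A$, starting slightly away from $D$.

\emph{First stage.} Over $A$ split $TM=V\oplus\nu\oplus\RR^{c+1}$, where $V\oplus\nu=\bigcap\ker\xi_i$. Scale to zero the components of $F_0$ and $b$ which involve $V$, and then those which involve $\RR^{c+1}$. This does not change $e^bF^*L_N$. What remains is a formal solution, on the bundle $\nu$ of rank $m$, of the following open relation on a map $\varphi$ to $N_j$ and a 1-form $\lambda$:
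\begin{center}
$\varphi$ is transverse, and $e^{d\lambda}\varphi^*L_{N_j}$ has zero kernel.
\end{center}
By \eqref{dim} and Lemma \ref{HG} it is homotopic to an $\cR$-structure. We spread these homotopies along the first collar. At its end we have a neighborhood $E$ of the zero section of $\nu$, a transverse map $\varphi:E\to N_j$, and a 1-form $\lambda$, such that the kernel of $\Lambda=e^{d\lambda}\varphi^*L_{N_j}$ is a foliation of codimension $m$.

\emph{Second stage.} Let $\delta\geq0$ be a smooth function which vanishes exactly for $t\le0$ and equals $1$ for $t\ge1$. Give $E\times\RR$ the Dirac structure
$$e^{-d(\delta(t)\lambda)}\big(\delta(t)\Lambda\big),$$
with $t$ a Casimir. For $t>1$ it is the pullback of $N_j\times\RR$ by $\varphi\times\id$. For $t<0$ it is a foliation with the zero leafwise form. Map the second collar to the zero section of $E$, letting $t$ decrease from $2$ to $-1$. Take for $F$ the projection of $TM$ to $\nu\oplus\RR^{c+1}$, and for $b$ the pullback of $d(\delta\lambda)$ by $F$.

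We check that this structure is layered, with $s_j=t$. Near a point $y\in E$ we have $\Lambda=e^B(s_I,p)^*\pi$. The symplectic space $W=C(\Lambda_y)/\ker\Lambda_y$ is nonzero by the bound on $|I|+q$. Choose a local map $w$ to $W$ whose differential at $y$ restricts to the quotient map on $C(\Lambda_y)$. Then $(s_I,w,p)^*(\pi_W+\pi)$ is gauge equivalent to $\Lambda$ and equal to it at $y$. By Lemma \ref{moser} we may assume that it equals $\Lambda$. At $t=0$ this gives a chart with the standard family $\delta(t)(\pi_W+\pi_s)$. At $t>0$ we rescale $w$ and $p$ by $\delta(t)^{-1/2}$, count $t$ among the coordinates of $\RR^a$, and absorb $W$ into $B$. In both cases $|I|+a$ is unchanged.

\emph{Third stage.} At $t=-1$ we have a Haefliger structure on $\nu\oplus\RR=\bigcap_{i\ge1}\ker\xi_i/V$. Extend it over the rest of $P$ by Haefliger's theorem. Map $P$ to the zero section, and take $b=0$ and $s_j<0$. Here $r=0$ and $a=n-j$, counting the remaining factor $\RR^c$. If $j=K$ this is the only stage, and no wall is created.

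Extend these data to a tubular neighborhood of $P$ and join them by Lemma \ref{glue}, leaving the factor $\RR^c$ alone. Near $D\cup P$ we obtain a formal map and a 2-form $b$, such that $L'=e^bF^*L_N$ equals $L$ near $D$ and has kernel $V$ along $P$. By adding to $b$ a form which vanishes on $P$ and near $D$, we give $L'$ the normal derivative of $L$. Lemma \ref{patch} then makes $L=L'$ near $D\cup P$, with $\dim\ker L\le j-2$ off $D\cup P$. This proves $(H_{j-2})$, with a small neighborhood of $D\cup P$ as the new $D$.
\end{proof}

\section{Wrinkles}\label{secwr}

The standard wrinkle is the germ along the disc $\mathcal D=\{|y|^2+z^2\le1,\ x=0\}$ of the map
$$g:\RR^{q-1}\times\RR\times\RR^k\to\RR^q,\qquad g(y,z,x)=\big(y,\ z^3+3(|y|^2-1)z+Q(x)\big),$$
where $Q$ is a nondegenerate diagonal quadratic form. Its \emph{regularized differential} is the surjection obtained from $dg$ by replacing the $z$-derivative of the last component, near $\mathcal D$, with a positive function.

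We use the wrinkling theorem of Eliashberg and Mishachev (\cite{EM1}; see also \cite[4.5.1]{EM2}). Consider a map from $Y$ to a foliated manifold, covered by a surjection from $TY$ to the normal bundle which is induced by the differential outside a compact set. The theorem gives a compactly supported homotopy of this pair, after which the map is transverse to the foliation except at finitely many disjoint, arbitrarily small wrinkles, and the surjection is its regularized differential.

Put $w(z,x)=z^3-3z+Q(x)$, and let $\gamma=[-1,1]\times0$ be the segment joining its two critical points. Let $\alpha$ be the nowhere vanishing 1-form obtained by regularizing $dw$ near $\gamma$ in the same way. We first eliminate the cusps of a wrinkle.

\begin{lemma}\label{close}
Let $q,k\ge2$. By a homotopy supported near $\mathcal D$, the wrinkle and its regularized differential can be changed so that $g$ is a submersion outside an open set $S\times U$, on which
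$$g(p,v)=\Phi(p,w(v)),$$
with regularized differential $d\Phi\circ(\id\times\alpha)$. Here $U\supset\gamma$ is an open ball, $J\supset w(U)$ is an interval, and $\Phi:S\times J\to\RR^q$ is an immersion. The manifold $S$ is a circle if $q=2$. If $q\ge3$, then $S=S^1\times S^{q-2}$, and the derivative $\partial_t\Phi$ along $J$ is null-homotopic in $\RR^q\setminus0$.
\end{lemma}
\begin{proof}
Write $w_a=z^3+3az+Q(x)$ and $a(y)=|y|^2-1$. Fix a small $\epsilon>0$ and a small $x_0\ne0$. Let $\Delta$ be the disc $\{(y,0,\chi(|y|)x_0):|y|\le1+3\epsilon\}$, where $\chi=0$ on $[0,1+\epsilon]$ and $\chi=1$ on $[1+2\epsilon,\infty)$. Choose a short arc $x(t)$ through $x_0$, not tangent to $\RR x_0$, with $Q(x(t))=t$. Then $(y,t)\mapsto(y,0,x(t))$ is a section of $g$ over the product of $\{|y|<1+4\epsilon\}$ with an interval.

In this product take the boundary of a solid torus $S^1\times D^{q-1}$ (of a disc, if $q=2$) which contains the flat disc $\{|y|\le1+3\epsilon,\ t=Q(x_0)\}$. Lift it by the section, and replace the lift of the flat disc by $\Delta$. The result is an embedded manifold $S$, which $g$ immerses. For $q\ge3$ its Gauss map has degree equal to the Euler characteristic of the solid torus, so it is null-homotopic.

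Extend $a$ from $\{|y|\le1+\epsilon\}$ to $S$, keeping it positive on the new part. Extend $g|_S$ to an immersion $\Phi(p,t)$ of codimension zero which is the identity over $\{|y|\le1+\epsilon\}$. Along the new part of $S$ the map $g$ is a submersion. Its kernel depends only on $|y|$ on $\Delta$ and only on $t$ elsewhere, so the trivialization of this kernel over the sphere $|y|=1+\epsilon$ extends. By the normal form for submersions, the coordinates extend to a neighborhood of $\mathcal D\cup S$ so that $g=\Phi(p,w_{a(p)}(z,x))$.

Next choose a smooth family $\phi_a(z)$, uniformly close to $z^3+3az$, which has exactly two critical points, both nondegenerate. We require it to equal $z^3+3az$ unless $|z|$ is small and $a$ exceeds a small negative constant. To obtain it, subtract a narrow bump from the derivative at $z=0$, and restore the integral where the derivative is positive. Add $\phi_a-z^3-3az$ to $w_a$, with a fixed cutoff in $x$. If the approximation is close, no critical points appear with $x\ne0$, so the regularization persists along the linear homotopy. Finally, changes of $z$, $x$ and $t$ depending smoothly on $p$ turn $\phi_{a(p)}+Q$ into $w$ near the segment between its critical points.
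\end{proof}

Call a function \emph{cylindrical} if its critical set is a union of closed submanifolds $\Sigma_l$, with disjoint neighborhoods $\Sigma_l\times\RR^2$ on which it is a Morse function $u_l$ of the second factor, critical only at $0$. Passing such a critical level attaches the product of $\Sigma_l$ with a two-dimensional handle. The next lemma is in the spirit of Asimov's round handles \cite{As}, and its use of mirror images goes back to Wilson \cite{Wi}. We write $\theta$ for the coordinate covector on an additional line $\RR$.

\begin{lemma}\label{cyl}
Let $k\ge3$. There are a cylindrical function $u:U\to J$, equal to $w$ outside a compact set, and compactly supported 2-forms $\beta_l$ on the planes $\RR^2$, nonzero at $0$, with the following properties.
\begin{enumerate}
\item[(i)] There are compact manifolds $C_l$ with $\partial C_l=\Sigma_l$, and disjoint embeddings $C_l\times\RR^2\subset U\times(0,1]$ which meet $U\times1$ in $\Sigma_l\times\RR^2$.
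\item[(ii)] The form $\Omega=du\wedge\theta+\sum\beta_l$ on $TU\oplus\RR$ is homotopic to $\alpha\wedge\theta$, with compact support, through nowhere vanishing decomposable 2-forms.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Step 1: an exchange of handles.} Let $2\le i\le k$, and let $X'$ be obtained from a $(k+1)$-manifold $X$ by attaching a handle $D^i\times D^{k+1-i}$. Write $D^i=D^i_{1/2}\cup(S^{i-1}\times[\frac12,1])$. Remove from $X'$ the cavity $S^{i-1}\times[\frac12,1]\times D^{k+1-i}_{1/2}$. Remove also a thin straight tube in the ball $D^i_{1/2}\times D^{k+1-i}$ which joins the cavity to $\partial X'$ and misses $D^i\times0$.

The cavity is a neighborhood of an unknotted sphere. So what is left is the boundary connected sum of $X'$ with $S^{k+1-i}\times D^i$, that is, $X'$ with a trivial $(k+1-i)$-handle. On the other hand, the ball minus the tube is $S^{k-1}\times D^2$, and the rest of the handle is $S^{i-1}\times S^{k-i}\times[\frac12,1]^2$, attached along two opposite sides of the square. Hence the cobordism formed by an $i$-handle and an adjacent trivial $(k+1-i)$-handle carries a cylindrical function, with the same behavior along its boundary.

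\emph{Step 2: removing the two Morse points.} Let $1\le j\le k-1$. In a thin tube around an arc on which a function increases, we can create a critical point of index $j$ at the start, attaching a trivial handle, and a cancelling point of index $j+1$ at the end. Call this a \emph{$j$-pair}. For the negative of the function it is a $(k-j)$-pair. If a $j$-pair starts beside a Morse point of index $k+1-j$, on the same level, Step 1 replaces these two points by cylindrical singularities. We say that the pair \emph{absorbs} the point.

The critical points of $w$ have index $i$ at level $-2$ and index $i+1$ at level $2$. The symmetry $w\mapsto-w$ exchanges $i$ and $k-i$, so we may assume $i\ge2$.

Suppose $i=k$. Absorb the lower point with a 1-pair, and lead the pair along $\gamma$ to just below the maximum. The end of the pair and the maximum together form $S^{k-1}\times D^2$, which we fill with a single cylindrical maximum.

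Suppose $i<k$, and put $j=k-i$, so that $1\le j\le k-2$. Absorb the lower point with a $(j+1)$-pair $T_1$, and lead $T_1$ along $\gamma$ and past the upper point. Absorb the upper point with a $j$-pair $T_2$ running next to $T_1$. Now end $T_1$. Its end has index $j+2\le k$, and we absorb it with a $(k-1-j)$-pair $T_3$. Finally, end $T_2$ and $T_3$ side by side. For the negative of the function, the end of $T_2$ has index $k-j$ and $T_3$ is a $(j+1)$-pair, which absorbs it. No Morse points remain.

All this takes place in an arbitrarily small closed ball $U_1$ around $\gamma$. Choose any forms $\beta_l$. Then $\Omega$ never vanishes. It is decomposable, because near $\Sigma_l$ it involves only three covectors.

\emph{Step 3: eight copies.} The form $\Omega$ differs from $\alpha\wedge\theta$ by an element
$$\varepsilon\in G=\pi_{k+1}\big(\widetilde{Gr}_2(\RR^{k+2})\big)=\pi_{k+1}\big(V_2(\RR^{k+2})\big),$$
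where $\widetilde{Gr}_2$ denotes oriented planes and $V_2$ denotes 2-frames. Projection of a frame to its first vector gives a map $G\to\pi_{k+1}(S^{k+1})=\ZZ$, whose kernel is a quotient of $\pi_{k+1}(S^k)=\ZZ/2$.

Let $R$ be the reflection $\theta\mapsto-\theta$. Changing the signs of all $\beta_l$ composes $\Omega$ with the involution $\iota(e_1\wedge e_2)=Re_1\wedge(-Re_2)$, which fixes $\alpha\wedge\theta$ and reverses the degree. Therefore $2(1+\iota)$ annihilates $G$.

Choose an arc in $U\setminus\gamma$ on which $w$ increases from below $-2$ to above $2$, and take $U_1$ disjoint from it. Near this arc create seven disjoint cancelling pairs of indices $i,i+1$, with critical values $-2,2$. If $i=k$, the arc need only cross the level $-2$, since the value of a local maximum can be raised afterwards. For $U_1$ small, each pair lies in a ball isomorphic to $(U_1,w)$. Regularizing these pairs does not change the homotopy class of $\alpha$.

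We now have eight such balls, counting $U_1$. The reflection $x_1\mapsto-x_1$ preserves $w$, so each can be identified with $U_1$ with either orientation. Insert the construction of Step 2 in all of them, using each combination of an orientation and a sign of the $\beta_l$ twice. The total error lies in $2(1+\iota)G=0$, which proves (ii).

Match the balls in couples with equal signs and opposite orientations. By the disc theorem we may identify $U$ with $\RR^{k+1}$ so that matched balls are mirror images in one hyperplane. Rotating about this hyperplane into $U\times(0,1]$ gives (i), each $\Sigma_l$ being now the union of a critical manifold and its mirror image.
\end{proof}

\section{Regularization in families}\label{secfam}

In this section all data depend on a parameter $s$ and are germs at $s=0$. A family $L_s$ of Dirac structures on $N$ is \emph{locally standard} of corank $q$ if locally $L_s=e^{B_s}p_s^*\pi_s$, with $B_s$ closed, $p_s$ a submersion to $\RR^q$, and $\pi_s$ a standard family, called a local model. The leaves of $L_0$ form a foliation of codimension $q$. Up to a contractible choice, a formal map to such a family is a map to $N$ together with a surjection onto the normal bundle of this foliation.

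\begin{theorem}\label{reg}
Let $(f,F)$ be a formal map from $Y$ to a locally standard family of corank $q$, holonomic outside a compact set. Assume that $k=\dim Y-q\ge3$ and that all local models have $a\ge2$. Then there is a homotopy $(f^\tau,F^\tau)$ of formal maps, into another family with the same local models, which is holonomic at $\tau=1$. It is a lift of $(f,F)$ for $\tau$ near $0$, and also outside a compact subset of $Y$.
\end{theorem}

For zero Poisson structures and no parameters this is a case of Thurston's theorem \cite{Th1}.

\begin{proof}
We use induction on the maximal length of the local models.

\emph{Step 1: wrinkling.} Apply the wrinkling theorem at $s=0$, and then Lemma \ref{close}. The formal map is now holonomic outside finitely many disjoint sets $S\times U$, which we treat separately. Each is mapped into a coordinate domain in $\RR^q\times\RR^c$ whose first projection is $p_s$. We choose the dependence on $s$ so that $p_sf_s=\Phi\circ(\id\times w)$ there for all $s$. Let \eqref{std} be the local model.

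Choose a nowhere vanishing vector field $Z$ on $S$. If $r\ge1$, we require the frame $(\partial_t\Phi,d\Phi(Z))$ to be homotopic to a constant symplectic pair in $W_1$. Such a $Z$ is found by lifting a null-homotopy of $\partial_t\Phi$ to 2-frames. Split $TS=T'\oplus\RR Z$, and use $\RR Z$ as the additional line in Lemma \ref{cyl}.

\emph{Step 2: leaves of dimension one.} For each $l$, consider $g_l=\Phi\circ(\id\times u_l):S\times\RR^2\to\RR^q$ and the line field
$$\ell=\ker(du_l\wedge\theta+\beta_l)\subset\RR Z\oplus\RR^2 .$$
It equals $\ker dg_l$ outside a compact set. Put $\xi_l=(\RR Z\oplus\RR^2)/\ell$. We claim that there is a family $\Lambda_s$ on $S\times\RR^2$ with local model $\pi_s$, equal to $g_l^*\pi_s$ outside a compact set, such that $C(\Lambda_0)$ is homotopic to $\ell$ with compact support.

If $r=0$, take $\ell\oplus\ell^\circ$. If $r\ge1$, write $\pi_s=\delta_1(s)(\pi_1+\pi_s')$, where $\pi'_s$ is a standard family of length $r-1$ on $\RR^q/W_1$. The normal bundle of $\ell$ is $T'\oplus\xi_l$. Off the support of $\beta_l$, the map $dg_l$ identifies it with $\RR^q$, and identifies the oriented plane bundle $\xi_l$ with the span of our frame. Spread the homotopy of the frame over an annulus in $\RR^2$. This gives a splitting
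$$T(S\times\RR^2)/\ell\;\cong\;(\RR^q/W_1)\oplus E,$$
where $E$ is a symplectic vector bundle, obtained from $W_1$ by replacing a symplectic plane with $\xi_l$. Outside a compact set the splitting and the symplectic form are those induced by $dg_l$.

The projection to $\RR^q/W_1$ defines a formal map to the family $\pi_s'$, holonomic outside a compact set, with kernel $\ell\oplus E$ of dimension at least $3$. By induction there is a family $\Lambda_s'$ with local model $\pi_s'$, which outside a compact set is the pullback of $\pi_s'$ under the map induced by $g_l$. Moreover $C(\Lambda'_0)$ is homotopic to $\ell\oplus E$ with compact support.

Carry the symplectic form of $E$ along this homotopy, and apply Lemma \ref{ample} to $\Lambda'_0$. We obtain a 1-form $\eta$ such that $\ker e^{d\eta}\Lambda_0'$ is a line field homotopic to $\ell$, and $e^{d\eta}\Lambda'_s=g_l^*(\pi_1+\pi_s')$ outside a compact set. The kernel remains a line for small $s$. By Lemma \ref{moser}, applied with $s$ as Casimirs just as in Proposition \ref{model}, $e^{d\eta}\Lambda_s'$ is locally a pullback of $\pi_1+\pi_s'$ by a submersion. So $\Lambda_s=\delta_1(s)\,e^{d\eta}\Lambda_s'$, obtained by multiplying the transverse Poisson structure by $\delta_1(s)$, proves the claim.

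\emph{Step 3: the homotopy of maps.} Shrink the planes $\RR^2$ to large discs containing all the compact sets above. By Lemma \ref{cyl}(i) there is a compactly supported homotopy $u^\tau:U\to J$ from $w$ to $u$, stationary near $\tau=0$, which as a function on $U\times[0,1]$ equals $u_l$ on $C_l\times\RR^2$. Deform $f$ by taking $\Phi\circ(\id\times u^\tau)$ as its $\RR^q$-component.

On $S\times C_l\times\RR^2$ this map factors through
$$g_l\times\id:\ S\times\RR^2\times\RR^c\longrightarrow N.$$
Give the source the pullback of $\Lambda_s$, gauge transformed by $(g_l\times\id)^*B_s$. Outside a compact subset of $\RR^2$ this is the pullback of $L_s$. Lemma \ref{glue} therefore produces a homotopy $f^\tau$ into a new family with the same local models. The map $f^1$ is transverse: near $S\times\Sigma_l$ it lifts the projection to $S\times\RR^2$, and elsewhere $du\ne0$.

\emph{Step 4: the homotopy of bundle maps.} Using the homotopies of line fields, identify the pullback to $S\times U\times[0,1]$ of the normal bundle with $T'\oplus\xi$. Here $\xi$ is the plane bundle on $U\times[0,1]$ which equals $\xi_l$ on $C_l\times\RR^2$ and is trivial elsewhere. Its trivialization, given near $\tau=0$ and outside a compact subset of $U$, extends over $U\times[0,1]$.

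At $\tau=0$ our surjection is $\id\oplus(\alpha,\theta)$. At $\tau=1$ the surjection induced by $df^1$ is homotopic to $\id\oplus(e_1,e_2)$, where $e_1\wedge e_2$ is a positive multiple of $\Omega$. Since $\pi_{k+1}(V_2)=\pi_{k+1}(\widetilde{Gr}_2)$, Lemma \ref{cyl}(ii) shows that these two frames are homotopic with compact support. Such a homotopy defines $F^\tau$.
\end{proof}

\section{A Dirac structure around the deep strata}\label{secreg}

\begin{proposition}\label{deep}
In Proposition \ref{model} one can arrange, in addition, that $(f,F)$ is holonomic near $Y$, and that $Y$ is a smooth domain along whose boundary $s_2f$ is a Casimir without critical points.
\end{proposition}

\begin{proof}
Two kinds of change preserve (a) and (b), after a homotopy of $L$. The first is a $C^0$-small change of $(f,F)$, since (b) is an open condition. The second replaces $F^*L_N$ by $e^{b_\tau}A_\tau F^*L_N$, where $A_\tau$ is a compactly supported path of automorphisms of $TO$ starting at the identity. In that case we replace $L$ by $A_\tau L$.

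\emph{Step 1: the walls.} We arrange that
\begin{equation}\label{wall}
ds_j\circ F=d(s_jf)\quad\text{near the preimage of the $j$-th wall.}
\end{equation}
Suppose this is done for $i<j$. In a chart $ds_I\circ F$ is surjective, so $\{s_if\ge0,\ i<j\}$ is a manifold with corners. Near the $j$-th wall there is a vector field on which $ds_j=1$, and on which $ds_i=0$ near the $i$-th wall for $i<j$. By moving $(f,F)$ with its flow we can make any $C^0$-small change of $s_jf$, keeping the earlier conditions. In particular, we make the zero set $H$ of $s_jf$ a hypersurface transverse to all faces of the manifold with corners.

Along $H$, both covectors in \eqref{wall} are nonzero on each of these faces. We seek a homotopy between them with the same property, beginning with the smallest faces. On a component of the intersection of $H$ with a face, the only obstruction is a relative degree, in $\ZZ$ or $\ZZ/2$. The face has dimension at least $n-K/2+2\ge6$. Adding to $\{s_jf\ge0\}$, within the face, a small trivial handle of index $1$ or $2$ keeps the component connected. It changes the degree of the Gauss map by one unit, with opposite signs for the two indices. So we can remove the obstruction.

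Lift the resulting homotopy of covectors to a path of automorphisms of $TO$ which preserve $d(s_if)$ near the $i$-th wall for $i<j$. Composing $F$ with these automorphisms gives \eqref{wall}.

\emph{Step 2: the faces.} Now $Y$ is the disjoint union of the submanifolds $Y_I=\{x\in Y:I(f(x))=I\}$, and the frontier of $Y_I$ lies in the $Y_{I'}$ with $I'\supsetneq I$. We make the formal map holonomic near each $Y_I$, in order of decreasing $|I|$. When we reach $Y_I$, only a compact part of it remains to be treated.

Near that part and near its image, use the functions $s_I$ to write source and target as products with $\RR^I$. By \eqref{wall} we then have a formal map $(f_s,F_s)$ from $Y_I$ to a locally standard family. The remaining component of $F$, from $\RR^I$ to the first factor of the target, affects neither transversality nor the pullback. We take it to be that of $df$. By (d),
$$k=n-|I|-q\ge4,\qquad a\ge n-K-(K/2-1).$$
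So Theorem \ref{reg} applies, unless $n=6$ and $I=\{2\}$.

In that case $Y_I=\partial Y$ is closed, and the target is a constant family of foliations of codimension one. The same conclusion is then Thurston's theorem \cite{Th2,Me}: on a closed manifold, a Haefliger structure of codimension one, together with a surjection of the tangent bundle onto its normal bundle, is homotopic to a foliation.

Let $\chi(s)$ be a cutoff function with small support, equal to $1$ near $0$. Use the formal map with $\tau=\chi(s)$, and join it to the old one by Lemma \ref{glue}. The result is holonomic near $Y_I$ and near the faces treated earlier. The functions $s_jf$ and condition \eqref{wall} are unchanged. Property (d) persists, since the local models and their parameters are unchanged.

It remains to check (a) and (b). Consider the homotopy of pullbacks obtained by letting $\tau$ increase from $0$ to $\chi(s)$. Locally in space and time, it is a gauge transform of the pullback of $\pi_s$ by a varying linear surjection, with $s$ fixed. Nearby surjections differ by automorphisms of the source. So the time derivative of the homotopy is locally the infinitesimal action of a smooth section of $\mathrm{End}(TO)\oplus\wedge^2T^*O$. A partition of unity makes this global, and integration shows that the change is of the second kind.
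\end{proof}

\section{Kernels of dimension at most two}\label{sectwo}

We use pure spinors in $\wedge TX$ (see \cite{Gu}). An almost Dirac structure of even rank on $X$ is the annihilator of a nowhere vanishing multivector field $\phi=\phi_0+\phi_2+\cdots$, with values in a flat line bundle with holonomy $\pm1$. The kernel is zero where $\phi_0\ne0$. It has dimension two where $\phi_0=0$ and $\phi_2\ne0$, and it is then the plane of $\phi_2$. Scaling by $c$ multiplies $\phi_{2i}$ by $c^i$. With a suitable sign convention, a 2-form $B$ acts by $\exp i_B$.

\begin{proposition}\label{degen}
Let $X$ be closed. Any Dirac structure of even rank on $X$ with $\dim\ker\le2$ is connected, by a smooth path of such Dirac structures, to one with spinor $h+v$. Here $h$ has degree zero and vanishes transversely, and $v$ is a bivector field tangent to a two-dimensional foliation defined near its support.
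\end{proposition}

\begin{proof}
\emph{Step 1: solving for $\phi_0$.} For functions $\lambda,y$, the form $d\lambda\wedge dy$ changes $\phi_0$ to $\phi_0+Z\lambda$, where $Z=\phi_2(\cdot,dy)$. It leaves $Z$ unchanged. Near each zero of $\phi_0$ we can choose $y$ with $Z\ne0$. By Thom transversality in finitely many flow boxes, small changes of this kind make $\phi_0$ vanish transversely along a hypersurface $\Sigma$, and make one such $Z$ have contact of finite order with $\Sigma$ at each point.

Hence a compact neighborhood $\mathcal N$ of $\Sigma$ is covered by finitely many compact sets $K_l$ of the following kind. Each lies inside a flow box of some $Z_l=\phi_2(\cdot,dy_l)$ whose exit end misses $\mathcal N$. For $g$ supported near $K_l$, integrate $g$ along the flow and cut off near the exit. The resulting function $\lambda$ satisfies $Z_l\lambda=g$ except near the exit. Such flow boxes persist under $C^0$-small changes of $\phi$.

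\emph{Step 2: thickening the zero set.} Call a function $u\ge0$ \emph{tame} if $u^c$ is smooth for every $c>0$. We arrange, by $C^0$-small exact gauge transformations, that
\begin{equation}\label{thick}
\phi_0=uh,
\end{equation}
where $h$ vanishes transversely, and $u$ is tame, vanishes on a neighborhood of $\{h=0\}$, and is positive outside $\Int\mathcal N$.

Start with $u=1$, and suppose that $u$ already vanishes near the zeros of $h$ in $K_1\cup\dots\cup K_{l-1}$. Let $\psi$ be a generic diffeomorphism close to the identity and supported near $K_l$. Applying Step 1 to $g=\phi_0\circ\psi-\phi_0$, we may assume that the orbits of $Z_l$ meet $\{h=0\}$ in isolated points near $K_l$.

Take a tame function $\mu$ equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Take $\chi\geq0$ equal to $0$ on $K_l$ and to $2$ off a small neighborhood of it. Apply Step 1 to
$$g=\big(\mu(h^2/\eta^2+\chi)-1\big)\phi_0 .$$
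As $\eta\to0$ we have $g=O(\eta)$ and $dg=O(1)$, while the time which an orbit spends in the support of $g$ tends to zero uniformly. So $\lambda\to0$ in $C^1$, and the gauge transformation is $C^0$-small. It multiplies $u$ by $\mu(h^2/\eta^2+\chi)$, and by a positive function near the exit. This completes the induction on $l$.

Put $\mathcal Z=\{u=0\}$. On $\Int\mathcal Z$ the kernel has constant dimension two, so $\phi_2$ is tangent to a foliation there.

\emph{Step 3: the degeneration.} Step 1 and a partition of unity give a linear operator $g\mapsto B(g)$, with values in exact 2-forms, such that $i_{B(g)}\phi_2=g$ on a fixed neighborhood of $\mathcal Z$. It loses at most one derivative. Choose a tame function $\kappa$, supported in $\Int\mathcal Z$ and positive on $\{h=0\}$. For small $\rho>0$ put
$$\epsilon=e^{-1/\rho},\qquad B_\rho=B\Big(\frac{h}{\kappa+\epsilon^{1/4}}\Big),\qquad L_\rho=e^{B_\rho}(\epsilon L_X),$$
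where $L_X$ is the structure obtained in Step 2.

Write $O^*(\epsilon^c)$ for a quantity each of whose derivatives in $(x,\rho)$ is $O(\epsilon^{c'})$ for every $c'<c$. If $c>0$, such a quantity extends smoothly by zero to $\rho\le0$. Every derivative of a tame function $u$ is $O(u^{c'})$ for every $c'<1$, so $1/(u+\epsilon^c)=O^*(\epsilon^{-c})$. In particular $B_\rho=O^*(\epsilon^{-1/4})$. Near $\mathcal Z$, the spinor of $L_\rho$ divided by $\epsilon$ is therefore
\begin{equation}\label{spin}
\frac{uh}{\epsilon}+\frac{h}{\kappa+\epsilon^{1/4}}+\phi_2+O^*(\epsilon^{1/2}).
\end{equation}
There are three regions to consider.
\begin{itemize}
\item On $\Int\mathcal Z$, multiply \eqref{spin} by $\kappa+\epsilon^{1/4}$. The result is $h+\kappa\phi_2+O^*(\epsilon^{1/4})$.
\item Near $\mathcal Z$ and off the support of $\kappa$, we have $h\ne0$. The first two terms of \eqref{spin} add up to $\epsilon^{-1}h(u+\epsilon^{3/4})$, whose inverse is $O^*(\epsilon^{1/4})$. Dividing by this sum leaves $1+O^*(\epsilon^{1/4})$.
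\item Off $\mathcal Z$, dividing the spinor of $L_\rho$ by $\phi_0$ leaves $1+O^*(\epsilon^{3/4})$.
\end{itemize}
So $L_\rho$ extends smoothly to $\rho=0$, with spinor $h+\kappa\phi_2$.

For a fixed small $\rho$, join $L_X$ to $L_\rho$ by scaling and then applying $\tau B_\rho$, $0\le\tau\le1$. By the same estimates, the spinor keeps a nonzero part of degree two near $\mathcal Z$ and a nonzero part of degree zero elsewhere. Hence $\dim\ker\le2$ along the whole path.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $n\le2$ every almost Dirac structure is integrable. For $3\le n\le5$ a generic $L$ has $\dim\ker L\le2$, and we put $Y=\emptyset$.

For $n\ge6$, Proposition \ref{deep} gives a Dirac structure $L_Y$ on a domain $Y$, with $L=e^bL_Y$ on $Y$ and $\dim\ker L\le2$ outside $\Int Y$. Near $X=\partial Y$ it is a path of Dirac structures on $X$, which we reparametrize to be constant. By Lemma \ref{ample}, $b|_X$ is homotopic to an exact form $d\eta$, keeping $\dim\ker\le2$. Extend $\eta$ to $Y$ and replace $L_Y$ by $e^{d\eta}L_Y$. After a homotopy, $L=L_Y$ on $Y$, and still $\dim\ker L\le2$ outside $\Int Y$.

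Add to $Y$ a collar carrying the path of Proposition \ref{degen}, and insert the reversed path just outside the new boundary. This does not change the homotopy class of $L$. Now $L$ is integrable on $Y$, and has spinor $h+v$ near $\partial Y$.

It remains to deform $L$ on $M_0=M\setminus\Int Y$, relative to the boundary. Extend $h+v$ to a spinor $\phi$ of $L$. After a perturbation, $\phi_0$ vanishes transversely along a hypersurface $\Sigma$. Extend the kernel along $\Sigma$ to a plane field $V$ near $\Sigma$, which is the given foliation near $\partial M_0$. Extend $v$ to a bivector field tangent to $V$, supported where $V$ is defined, and equal to $\phi_2$ on $\Sigma$.

The spinors $\phi$ and $\phi_0+v$ have the same kernel and normal derivative along $\Sigma$, so by Lemma \ref{patch} we may assume that they agree near $\Sigma$. Off $\Sigma$ both define graphs of bivector fields, and we interpolate linearly. Thus $L$ is homotopic, relative to $\partial M_0$, to the structure with spinor $\phi_0+v$.

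The bundle $TM/V$ has rank $n-2$, and $\dim\Sigma=n-1$. By Haefliger's theorem, the Haefliger structure of the given foliation extends over $\Sigma$. By Gromov's theorem, $V$ is then homotopic, relative to the boundary, to a foliation near $\Sigma$. Carry $v$ along this homotopy, and cut it off where $V$ ceases to be integrable, keeping it nonzero on $\Sigma$.

Near the support of $v$, the spinor $\phi_0+v$ now describes a family of almost Dirac structures on the leaves of a two-dimensional foliation, so it is integrable. Elsewhere it describes $T^*M$. Together with the structure on $Y$, this is a Dirac structure on $M$ homotopic to $L$.
\end{proof}

\section{Final remarks and questions}\label{remarks}

\subsection{Odd rank}
Theorem \ref{reg} does not depend on parity, and Lemma \ref{ample} would handle the stratum $j=1$. Our proof stops at $j=3$, where inequality \eqref{dim} fails, and Proposition \ref{degen} has no evident analogue. We do not know whether Theorem \ref{main} holds for odd rank.

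\subsection{Prequantization}
The prequantization condition of \cite{WZ} asks that a canonical class in the Lie algebroid cohomology $H^2_L(M)$ come from an integral class on $M$. Our construction does not control this class. Does every homotopy class of even rank contain a prequantizable Dirac structure, or even one for which the class vanishes, as it does in the LeBrun example?

\end{document}
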